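\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\lo}{\mathrm{l.o.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
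\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\allowdisplaybreaks

\begin{document}

\title[Blow up for the Maxwell--Pauli system]{Smooth blow up on a circle for the Maxwell--Pauli system with anomalous magnetic moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Maxwell--Pauli system in dimension $3$ has smooth finite energy solutions that blow up in finite time whenever the gyromagnetic factor satisfies $g>2$. There is no nucleus or external field, and the fine structure constant is arbitrary, so the physical constants of the electron are covered. The whole charge concentrates on a circle $\Gamma$, near which
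\[
|\psi|\sim\frac1{T-t}f\Big(\frac{\operatorname{dist}(X,\Gamma)}{T-t}\Big),\qquad
|B|\sim\frac1{(T-t)^2}b\Big(\frac{\operatorname{dist}(X,\Gamma)}{T-t}\Big).
\]
The threshold is sharp: for $0\le g\le2$ the energy norm of every smooth solution stays bounded.

The profile $(f,b)$ is a fixed point in a class of monotone magnetic fields. We correct it to infinite order, and then integrate away from the singular time with an energy estimate that loses only a power of $T-t$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Consider the Maxwell--Pauli system in the Coulomb gauge,
\begin{equation}\label{eq:MP}
\begin{cases}
i\p_t\psi=H(A)\psi+\kappa\big((-\Delta)^{-1}|\psi|^2\big)\psi,\\
\Box A=\PP J(\psi,A),\qquad \dv A=0,
\end{cases}
\end{equation}
for $\psi(t,X)\in\C^2$ and $A(t,X)\in\R^3$, $X\in\R^3$. Here $\Box=\p_t^2-\Delta$, $\PP$ is the projection onto divergence free fields, and
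\begin{equation}\label{eq:HJ}
H(A)=D_A^2-\tfrac g2\,\sigma\cdot B,\qquad
J(\psi,A)=2\Re(\psi^*D_A\psi)+\tfrac g2\curl(\psi^*\sigma\psi),
\end{equation}
where $D_A=-i\nabla-A$, $B=\curl A$, and $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices.

The system describes a nonrelativistic particle of spin $\frac12$ in the electromagnetic field that it generates. The number $g$ is the gyromagnetic factor. Dirac's value is $g=2$, and the measured value for the electron is $g=2.0023\ldots$. The parameter $\kappa\in\{0,1\}$ distinguishes the two models in use. For $\kappa=1$, \eqref{eq:MP} couples the Pauli equation to the full Maxwell equations. For $\kappa=0$ the Coulomb self-interaction is dropped, as in \cite{K-20,K-thesis}. The flow conserves the mass $m=\|\psi\|_{L^2}^2$ and the energy
\[
\cH=\la\psi,H(A)\psi\ra+\frac\kappa2\big\||\psi|^2\big\|_{\dot H^{-1}}^2+\frac12\|\p_tA\|_{L^2}^2+\frac12\|B\|_{L^2}^2 .
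\]
We have absorbed the charge into $\psi$, so that $m/4\pi$ is the fine structure constant. The energy space for $(\psi,A,\p_tA)$ is $H^1\times\dot H^1\times L^2$.

\medskip

Without the spin term, \eqref{eq:MP} is the Maxwell--Schr\"odinger system, and no singularity forms. Guo, Nakamitsu and Strauss \cite{GNS-95} constructed global weak solutions, Nakamura and Wada \cite{NW-07} proved global wellposedness for regular data, and Bejenaru and Tataru \cite{BT-09} reached the energy space. For $g=2$, Kieffer \cite{K-20} constructed global finite energy weak solutions. His result allows several electrons and nuclei, under assumptions that make the energy bounded below. See also \cite{GMM-25} for the related Pauli--Darwin and Pauli--Poisswell equations.

\medskip

The spin term can make the energy unbounded below, and this happens in two ways. For $g=2$ it happens in the presence of a nucleus of large charge, by the work of Fr\"ohlich, Lieb and Loss \cite{FLL-86} and the zero modes of Loss and Yau \cite{LY-86}. For $g>2$ it happens for every $m>0$ and without any nucleus. Indeed,
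\begin{equation}\label{eq:convex}
H(A)=\tfrac g2(\sigma\cdot D_A)^2+\big(1-\tfrac g2\big)D_A^2,
\end{equation}
so $\la\psi,H(A)\psi\ra<0$ for a zero mode of $\sigma\cdot D_A$. Under $(\psi,A)\mapsto(\lambda^{3/2}\psi(\lambda\cdot),\lambda A(\lambda\cdot))$ this term scales like $\lambda^2$, and the Coulomb and magnetic energies only like $\lambda$. We refer to \cite{LS-10} for the static theory.

An energy that is unbounded below need not produce a singularity in a conservative flow. The question whether energetic stability decides dynamical stability for the Maxwell--Pauli equations is posed in \cite[Chapter 1]{K-thesis}. The existence of finite time blow up is raised in \cite[Section 6.2]{K-thesis}, in the setting $g=2$ with nuclei. To our knowledge no blow up solution has been constructed in either unstable regime.

We settle the question for the system \eqref{eq:MP} and all $g\ge0$: blow up in the energy space occurs exactly when $g>2$.

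\begin{thm}\label{thm:main}
Let $g>2$. There are smooth positive radial functions $f,b$ on $\R^2$, with $f$ in the Schwartz class and $b(y)=O(|y|^{-3})$, such that the following holds. Let $\kappa\in\{0,1\}$ and $m>0$, and set
\[
R=\frac{m}{2\pi\|f\|_{L^2(\R^2)}^2},\qquad \Gamma=\{X\in\R^3:X_1=0,\ X_2^2+X_3^2=R^2\}.
\]
Then there are $T>0$ and a solution $(\psi,A)\in C^\infty([0,T);H^\infty(\R^3))$ of \eqref{eq:MP} with mass $m$, for which $|\psi|$ and $B$ are axisymmetric and which has the following properties.
\begin{enumerate}
\item The solution blows up in the energy space at time $T$. For $0\le t<T$,
\begin{equation}\label{eq:rate}
\|\nabla\psi(t)\|_{L^2}\simeq\|B(t)\|_{L^2}\simeq\frac1{T-t}.
\end{equation}
\item As $t\to T$, $|\psi(t)|^2\ud X$ converges weakly to the uniform measure of mass $m$ on $\Gamma$. At the points $X=(0,R,0)+(T-t)(y_1,y_2,0)$,
\begin{equation}\label{eq:core}
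(T-t)|\psi(t,X)|\to f(y),\qquad (T-t)^2B(t,X)\to(0,0,-b(y))
\end{equation}
in $C^\infty_{\rm loc}(\R^2_y)$.
\item Let $r_0>0$ and $\Omega=\{\operatorname{dist}(X,\Gamma)>r_0\}$. Then $\|\psi(t)\|_{L^2\cap L^\infty(\Omega)}\lesssim_{N,r_0}(T-t)^N$ for every $N$, and $B(t)$ converges in every $H^s(\Omega)$ as $t\to T$.
\end{enumerate}
\end{thm}

Smooth solutions are determined by their data (Lemma \ref{lem:unique}), so these data have no global smooth solution. The other half of the dichotomy is an elementary consequence of the conservation laws.

\begin{prop}\label{prop:stable}
If $0\le g\le2$, the energy norm of any smooth solution of \eqref{eq:MP} is bounded in terms of its mass and energy.
\end{prop}

\begin{rem}
The case $g=2$ with a supercritical nucleus is not covered by Theorem \ref{thm:main}. We also make no claim about the stability of our solutions, or about blow up at a single point.
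\end{rem}

\begin{rem}
The closest results concern the Zakharov system, where a Schr\"odinger field is coupled to a scalar wave. Glangetas and Merle \cite{GM-94} found self-similar blow up at the scale $T-t$ in dimension two, by perturbing the ground state of the cubic Schr\"odinger equation. Blow up in dimension three was obtained recently by Yin \cite{Y-26} and by Liu \cite{L-26}. For nonlinear Schr\"odinger equations, standing rings built on a lower dimensional singularity go back to Rapha\"el \cite{R-06}. Blow up on a circle in $\R^3$ is due to Holmer and Roudenko \cite{HR-11} and to Zwiers \cite{Z-11}.
\end{rem}

\subsection{Strategy of the proof}
We reverse time, so that the singularity is at $t=0$, and we work with axisymmetric solutions. Let $x\in\R^2$ be the position relative to $\Gamma$ in a meridian plane. In the region $|x|\sim t$ the field changes on the time scale $t$, while the gap of $H(A)$ above its lowest eigenvalue has size $t^{-2}$. Hence $\psi$ stays close to the instantaneous ground state, and the current of this state drives the field.

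\medskip\noindent
\textit{Step 1.} Construction of the profile.
The leading order is the ODE system \eqref{eq:profile}, which is singular at the origin and on the light cone. It has no small parameter. The main observation is that if a radial magnetic field is nonnegative and nonincreasing, then so is the current of its radial ground state divided by the radius. The solution of the self-similar Amp\`ere law that is regular on the light cone is an average of this quotient. Thus the class of monotone fields is preserved, and Schauder's theorem applies for every $g>2$. The same monotonicity shows that the radial state is the simple ground state among all angular momenta and both spins.

\medskip\noindent
\textit{Step 2.} Expansion in the core region.
The curvature of $\Gamma$, the electric potential and the term $i\p_t\psi$ are smaller by powers of $t$. We remove them by successive corrections, following the general scheme of \cite{KST-08}. Each correction solves a wave equation with a nonlocal term, which may be resonant. We treat this with the technique of \cite{Y-26}: the analytic Fredholm theorem makes the inverse meromorphic in the degree of homogeneity, and a pole only contributes powers of $\log t$.

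\medskip\noindent
\textit{Step 3.} The approximate solution.
We sum the series by Borel's method, which \cite{Y-26} also uses to reach smooth solutions. We then add a smooth electromagnetic field that vanishes to infinite order on $\Gamma$ at $t=0$. All errors, including the one in the Gauss law, become $O(t^\infty)$.

\medskip\noindent
\textit{Step 4.} The exact solution.
Following Merle \cite{M-90}, we solve from times $t_n\to0$ and pass to the limit. The equations have coefficients of size $t^{-2}$, but after the phase is split off, a modified energy grows only at the rate $t^{-1}$. Derivatives appear in both coupling terms. We recover them by differentiating the Pauli equation in time, as in \cite{OT-92}.

\subsection{Notation}
From now on $\gamma=g/2$ and $\delta=\gamma-1$. Except in Proposition \ref{prop:stable} we assume $\delta>0$. We write $\la u,v\ra=\int u^*v$, $\|\cdot\|$ for the $L^2$ norm, $\|u\|_{H^s}=\|(1-\Delta)^{s/2}u\|$, $H^\infty=\bigcap_sH^s$, and $\la y\ra=(1+|y|^2)^{1/2}$. A smooth solution is one that is $C^\infty$ in time with values in $H^\infty$. A dot denotes $\p_t$.

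Implicit constants may depend on $g$, $m$ and the number of derivatives, but not on $t$. A quantity is $O(t^\infty)$ if it is bounded by $C_Nt^N$ for every $N$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and $\sqrt{1-\chi^2}$ smooth. We will often use the bound
\begin{equation}\label{eq:Newton}
\|(-\Delta)^{-1}q\|_{L^\infty(\R^3)}+\|\nabla(-\Delta)^{-1}q\|_{H^{s+1}(\R^3)}\lesssim\|q\|_{L^1}+\|q\|_{H^s},\qquad s\ge0 .
\end{equation}

\section{Preliminaries}

\subsection{Uniqueness and the energy bound}

\begin{lem}\label{lem:unique}
Two smooth solutions of \eqref{eq:MP} with the same data $(\psi,A,\p_tA)$ coincide.
\end{lem}

\begin{proof}
Work on a compact time interval. Let $u=\psi_1-\psi_2$, $w=A_1-A_2$, and let $H_1,H_2$ be the two Hamiltonians, with the Coulomb term included. Then $i\dot u=H_1u+F$ with $F=(H_1-H_2)\psi_2$. Put
\[
Y^2=\|u\|^2+\|\dot u\|^2+\|w\|_{H^2}^2+\|\dot w\|_{H^1}^2 .
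\]
We have $\|F\|+\|\dot F\|\lesssim Y$. The equation gives $\|u\|_{H^2}\lesssim Y$, and hence $\|\dot H_1u\|+\|\Box w\|_{H^1}\lesssim Y$. The $L^2$ identities for $u$ and $\dot u$ and the wave energy identity give $|\p_tY^2|\lesssim Y^2$. Thus $Y=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
By \eqref{eq:convex} all terms of $\cH$ are nonnegative. This bounds $\|\p_tA\|$ and $\|\nabla A\|=\|B\|$. By the diamagnetic and Sobolev inequalities,
\[
\|D_A\psi\|^2\le\cH+\gamma\|B\|\|\psi\|_{L^4}^2\le\cH+C(m,\cH)\|D_A\psi\|^{3/2}.
\]
Hence $\|D_A\psi\|$ is bounded, and so is $\|\nabla\psi\|\le\|D_A\psi\|+\|A\|_{L^6}\|\psi\|_{L^3}$.
\end{proof}

\subsection{Gauge and symmetry reductions}\label{subsec:sym}
It is convenient to leave the gauge free. Given $(\psi,A)$, a real scalar potential $\phi$ and a real function $\mu(t)$, put $E=-\p_tA-\nabla\phi$ and $\cC=(\kappa-1)(-\Delta)^{-1}$. Define the errors
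\begin{equation}\label{eq:errors}
\begin{aligned}
\cE_\psi&=\big(H(A)+\phi+\mu+\cC|\psi|^2\big)\psi-i\p_t\psi,\\
\cE_\phi&=\dv E-|\psi|^2,\\
\cE_A&=\curl B-\p_tE-J(\psi,A).
\end{aligned}
\end{equation}
From $\dv J(\psi,A)=-2\Im(\psi^*H(A)\psi)$ we get
\begin{equation}\label{eq:continuity}
\p_t\cE_\phi+\dv\cE_A=-\p_t|\psi|^2-\dv J=2\Im(\psi^*\cE_\psi).
\end{equation}

Suppose that the three errors vanish on $(0,T]$, that $\psi,A,\nabla\phi$ are smooth with values in $H^\infty$, and that $\phi(t)\in L^6$. Let $\Theta=\Delta^{-1}\dv A$. It is bounded, $\nabla\Theta\in H^\infty$, and $\phi+\p_t\Theta=(-\Delta)^{-1}|\psi|^2$. Therefore
\begin{equation}\label{eq:gauge}
\big(e^{-i\Theta+i\int_T^t\mu}\,\psi,\ A-\nabla\Theta\big)
\end{equation}
is a smooth solution of \eqref{eq:MP}. Moreover, \eqref{eq:MP} is invariant under the time reversal
\begin{equation}\label{eq:reversal}
(\psi,A)(t)\mapsto(\sigma_2\overline\psi,-A)(T-t).
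\end{equation}
So it suffices to find a zero of \eqref{eq:errors} on $(0,T]$ that is singular at $t=0$.

Let $O_\varphi$ be the rotation by the angle $\varphi$ about the $X_1$ axis. We call $(\psi,\phi,A)$ \emph{equivariant} if
\[
\psi(O_\varphi X)=e^{i\varphi(1-\sigma_1)/2}\psi(X),\qquad \phi(O_\varphi X)=\phi(X),\qquad A(O_\varphi X)=O_\varphi A(X).
\]
All operations in \eqref{eq:errors} preserve equivariance. Put $r=(X_2^2+X_3^2)^{1/2}$ and $x=(X_1,r-R)$, so that $|x|=\operatorname{dist}(X,\Gamma)$. We identify an equivariant field with its restriction to $\{X_3=0,\ X_2>0\}$, viewed as a function of $x$. With $D_j=-i\p_j-A_j$ and $r=R+x_2$, we then have $\nabla\phi=(\p_1\phi,\p_2\phi,0)$ and
\begin{equation}\label{eq:cyl}
\begin{gathered}
\dv A=\p_1A_1+\p_2A_2+\frac{A_2}r,\qquad
\curl A=\Big(\p_2A_3+\frac{A_3}r,\,-\p_1A_3,\,\p_1A_2-\p_2A_1\Big),\\
D_A=\Big(D_1,\,D_2,\,\frac{1-\sigma_1}{2r}-A_3\Big),\qquad
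D_A^2=D_1^2+D_2^2-\frac irD_2+\Big(\frac{1-\sigma_1}{2r}-A_3\Big)^2 .
\end{gathered}
\end{equation}
Setting $1/r=0$ gives the \emph{planar} operators $\dv^0$, $\curl^0$, $H^0$, $J^0$. We also write $\Box^0=\p_t^2-\p_1^2-\p_2^2$.

\subsection{Existence of the profile}
Radial functions on $\R^2$ are written as functions of $\rho=|y|$. To a radial field $b$ we associate
\begin{equation}\label{eq:ah}
a(\rho)=\frac1\rho\int_0^\rho b(s)s\ud s,\qquad h(\rho)=\int_0^\rho a(s)\ud s,\qquad \mathbf a(y)=\frac{a(\rho)}\rho(-y_2,y_1,0).
\end{equation}
Thus $\dv^0\mathbf a=0$ and $\curl^0\mathbf a=(0,0,b)$.

\begin{lem}\label{lem:profile}
There are $\omega>0$ and positive radial functions $f,b\in C^\infty(\R^2)$ such that
\begin{equation}\label{eq:profile}
\begin{cases}
-\Delta f+(a^2-\gamma b+\omega)f=0,\\
(\rho^2-1)b'+3\rho b=-2f(af+\gamma f'),
\end{cases}
\end{equation}
and
\begin{equation}\label{eq:sign}
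f'+af<0\qquad\text{for }\rho>0 .
\end{equation}
The function $f$ is in the Schwartz class. For every multi-index $\alpha$, $\p^\alpha b=O(\la y\ra^{-3})$ and $\p^\alpha\mathbf a=O(\la y\ra^{-1})$.
\end{lem}

\begin{proof}
Let $0<\eta\le1$ be a constant, to be fixed in Step 3. Let $\cB$ be the set of nonincreasing functions $b:(0,\infty)\to[0,1]$ with $b\ge\eta$ on $(0,1)$. It is convex, and it is compact in $L^1(e^{-\rho}\ud\rho)$ by Helly's selection theorem. For $b\in\cB$, the function $a/\rho$ is nonincreasing, $\rho a$ is nondecreasing, and $\rho b/2\le a\le\rho/2$.

\medskip\noindent
\textit{Step 1. The radial ground state.}
Let $b\in\cB$. Since
\begin{equation}\label{eq:Vlower}
a^2-\gamma b\ge\tfrac14\rho^2b^2-\gamma b\ge-\gamma^2\rho^{-2},
\end{equation}
the essential spectrum of $-\Delta+a^2-\gamma b$ on radial functions lies in $[0,\infty)$. Integration by parts gives the Aharonov--Casher factorization \cite{AC-79},
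\[
\int_0^\infty\big(|u'|^2+(a^2-\gamma b)|u|^2\big)\rho\ud\rho=\int_0^\infty\big(|u'+au|^2-\delta b|u|^2\big)\rho\ud\rho .
\]
It is known that $g>2$ produces a bound state, see \cite{BEZ-98}, but we need a uniform bound. Choose a compactly supported Lipschitz function $v$, equal to $1$ on $[0,1]$, with
\[
\int_0^\infty|v'|^2\rho\ud\rho<\delta\eta\int_0^1e^{-\rho^2/2}\rho\ud\rho .
\]
A logarithmic cutoff has this property. Test with $u=e^{-h}v$ and use $0\le h\le\rho^2/4$. It follows that the bottom of the spectrum is an eigenvalue $-\omega$ with $\omega_0\le\omega\le\delta$, where $\omega_0>0$ is independent of $b\in\cB$. This eigenvalue is simple, with a positive eigenfunction $f\in C^1(\R^2)$. We normalize $f(0)=1$.

By \eqref{eq:Vlower} and the maximum principle, there are $c,\rho_1>0$ independent of $b$ such that
\begin{equation}\label{eq:fdecay}
f(\rho)\le f(\rho_1)e^{-c(\rho-\rho_1)},\qquad\rho\ge\rho_1 .
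\end{equation}
By the equation, $f'$ also decays exponentially. Harnack's inequality gives $f(1)\ge c_0>0$, where $c_0$ depends only on $\gamma$ and not on $\eta$.

\medskip\noindent
\textit{Step 2. Monotonicity of the current.}
Put $P=-\rho e^{-h}(f'+af)$. The eigenvalue equation is equivalent to
\begin{equation}\label{eq:P}
P'=\rho G,\qquad G=e^{-h}(\delta b-\omega)f .
\end{equation}
The function $P$ vanishes at $0$ and at infinity, and $\delta b-\omega$ is nonincreasing. Hence $P\ge0$. Consequently $e^hf$ and $f$ are nonincreasing and at most $1$.

We claim that $M=P/\rho^2$ is nonincreasing. We have $\rho M'=G-2M$. If $G(\rho)\le0$, then $M'(\rho)\le0$ because $M\ge0$. If $G(\rho)>0$, then the three factors of $G$ are positive and nonincreasing on $(0,\rho]$. In that case $2M(\rho)=2\rho^{-2}\int_0^\rho G(s)s\ud s\ge G(\rho)$. This proves the claim. Also $M\le\delta a/\rho$, since $G\le\delta b$.

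It follows that
\begin{equation}\label{eq:j}
j:=-\frac{2f(af+\gamma f')}\rho=2\gamma(e^hf)M+2\delta f^2\frac a\rho
\end{equation}
is positive and nonincreasing, and that
\begin{equation}\label{eq:jbounds}
2\delta f^2\frac a\rho\le j\le2\delta(\gamma+1)\frac a\rho .
\end{equation}

\medskip\noindent
\textit{Step 3. The fixed point.}
Define
\[
\cI j(\rho)=\frac12\int_0^1\sqrt s\,j\big(\sqrt{1-s+s\rho^2}\big)\ud s,\qquad \Phi(b)=\frac{\cI j}{\cI j(0)} .
\]
By Step 2, $\Phi(b)$ is nonincreasing with values in $(0,1]$. For $\rho\le1$ we have $a(\rho)\le\min\{\rho/2,a(1)/\rho\}\le\sqrt{a(1)}$. Hence \eqref{eq:jbounds} gives
\[
\cI j(0)\le\int_0^1j\rho\ud\rho\le2\delta(\gamma+1)\sqrt{a(1)},\qquad
\cI j(1)=\frac{j(1)}3\ge\frac23\delta c_0^2\,a(1).
\]
Since $a(1)\ge\eta/2$, we obtain $\Phi(b)(1)\ge c_1\sqrt\eta$ with $c_1>0$ depending only on $\gamma$. We take $\eta=\min\{1,c_1^2\}$. Then $\Phi$ maps $\cB$ into itself.

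To see that $\Phi$ is continuous, let $b_n\to b$ in $\cB$. Then $a_n\to a$ locally uniformly. By elliptic estimates, every subsequence has a further subsequence along which $\omega_n$ converges and $f_n$ converges in $C^1_{\rm loc}$. By \eqref{eq:fdecay}, the limit is a nonnegative $L^2$ eigenfunction for $b$, equal to $1$ at the origin. So it is $f$. Thus $j_n\to j$ pointwise and boundedly on $(0,\infty)$, and $\Phi(b_n)\to\Phi(b)$.

Schauder's theorem gives $b=\Phi(b)$. After multiplying $f$ by $(\cI j(0))^{-1/2}$, we have $b=\cI j$, with $j$ defined by the first expression in \eqref{eq:j}.

\medskip\noindent
\textit{Step 4. Regularity and decay.}
If $b\in W^{k,\infty}_{\rm loc}(0,\infty)$, then $f\in W^{k+2,\infty}_{\rm loc}(0,\infty)$, so $j$ and $b=\cI j$ lie in $W^{k+1,\infty}_{\rm loc}(0,\infty)$. Hence $f$ and $b$ are smooth for $\rho>0$, including at $\rho=1$. An integration by parts in $s$ gives $(\rho^2-1)b'+3\rho b=\rho j$, which is the second equation in \eqref{eq:profile}. Near the origin it reads
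\[
(1-|y|^2)\nabla b=3by+2f^2y\int_0^1b(sy)s\ud s+\gamma\nabla(f^2).
\]
So $b$ is Lipschitz there. If $b\in C^{k,1/2}$ near $0$, then $f\in C^{k+2,1/2}$, and hence $b\in C^{k+1,1/2}$. Thus $f,b,\mathbf a$ are smooth on $\R^2$.

For $\rho>1$,
\[
b(\rho)=(\rho^2-1)^{-3/2}\int_1^\rho(s^2-1)^{1/2}j(s)s\ud s .
\]
This gives $b=O(\rho^{-3})$ and $a=O(\rho^{-1})$. The bounds on the derivatives follow by differentiating \eqref{eq:profile} and $a'=b-a/\rho$.

Finally, $G<0$ for large $\rho$ because $b\to0$. Since $\int_0^\infty G\rho\ud\rho=0$, the monotonicity of $b$ gives $G>0$ near $0$. By \eqref{eq:P}, $P>0$ on $(0,\infty)$, which is \eqref{eq:sign}.
\end{proof}

\subsection{Spectral properties}
Let $Q=(f,0)^{\mathsf T}$, and let $L=H^0(\mathbf a)+\omega$ on $L^2(\R^2,\C^2)$, with domain $H^2$.

\begin{lem}\label{lem:L}
We have $\ker L=\C Q$, and there are $c,C>0$ such that
\begin{equation}\label{eq:Lcoercive}
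\la Y,LY\ra\ge c\|Y\|_{H^1}^2-C|\la Q,Y\ra|^2,\qquad Y\in H^1(\R^2,\C^2).
\end{equation}
Let $L^{-1}$ be the inverse of $L$ on $Q^\perp$, extended by $L^{-1}Q=0$. It is bounded from $\la y\ra^{-N}H^k$ to $\la y\ra^{-N}H^{k+2}$ for all integers $k,N\ge0$.
\end{lem}

\begin{proof}
The operator $L$ is diagonal in spin. On the second component $L\ge\omega$, because $b>0$. On the first component it commutes with rotations. In the radial sector it is nonnegative with kernel $\C f$, by the construction of $f$.

Let $Y=(f(\rho)v(\rho)e^{il\vartheta},0)^{\mathsf T}$ be smooth and compactly supported, where $\vartheta$ is the polar angle and $l\ne0$. Then
\begin{align*}
\frac1{2\pi}\la Y,LY\ra&=\int_0^\infty f^2\Big(|v'|^2+\Big(\frac{l^2}{\rho^2}-\frac{2la}\rho\Big)|v|^2\Big)\rho\ud\rho\\
&=\int_0^\infty f^2\Big|v'-\frac l\rho v\Big|^2\rho\ud\rho-2l\int_0^\infty f(f'+af)|v|^2\ud\rho .
\end{align*}
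Use the first line if $l<0$, and the second line with \eqref{eq:sign} if $l>0$. In both cases $\la Y,LY\ra$ dominates the integral of $|Y|^2$ against a weight that is positive for $\rho>0$. By Fatou's lemma this extends to all $H^1$ functions in the sector. Hence $L\ge0$ and $\ker L=\C Q$.

The essential spectrum of $L$ is $[\omega,\infty)$, so $0$ is an isolated eigenvalue. With elliptic estimates, this gives \eqref{eq:Lcoercive} and the case $N=0$ of the last assertion. The operator $L-(-\Delta+\omega)$ has order one, and its coefficients are $O(\la y\ra^{-1})$ with all derivatives. Also $(-\Delta+\omega)^{-1}$ maps $\la y\ra^{-N}H^k$ to $\la y\ra^{-N}H^{k+2}$. The general case follows by induction on $N$.
\end{proof}

\section{Analysis in the core region}\label{sec:core}

In this section we solve \eqref{eq:errors} in formal series at $(t,x)=0$. Let
\[
\mathbb H=([0,\infty)\times\R^2)\setminus\{0\},\qquad \zeta=(t^2+|x|^2)^{1/2},\qquad \Lambda=t\p_t+x\cdot\nabla_x .
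\]
For an integer $d$ we use three spaces of functions of \emph{degree} $d$.
\begin{itemize}
\item $\cA^d$ consists of the smooth functions on $\mathbb H$ that are annihilated by a power of $\Lambda-d$.
\item $\cS^d\subset\cA^d$ consists of the finite sums $t^d\sum_j(\log t)^jF_j(x/t)$ with Schwartz functions $F_j$.
\item $\cT^d$ consists of the functions $t^dp(\log t)$ with $p$ a real polynomial.
\end{itemize}
Along each ray, a function $F\in\cA^d$ is $\zeta^d$ times a polynomial in $\log\zeta$. For $t>0$ it is a finite sum
\begin{equation}\label{eq:Aform}
F=t^d\sum_j(\log t)^jF_j(x/t),\qquad |\p^\alpha F_j(y)|\lesssim\la y\ra^{d+1-|\alpha|},
\end{equation}
where $j!\,F_j=((\Lambda-d)^jF)(1,\cdot)$. Derivatives lower the degree by one, and multiplication by $\cA^d$ or $\cT^d$ maps $\cS^e$ to $\cS^{d+e}$.

We will use the following extension property.
\begin{equation}\label{eq:extension}
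\parbox{0.8\textwidth}{If $U$ is smooth for $t>0$, is annihilated by a power of $\Lambda-d$, and $\Box^0U\in\cA^{d-2}$, then $U\in\cA^d$.}
\end{equation}
Indeed, for $x_0\ne0$ the domain of dependence $\{0\le t\le1,\ |x-x_0|\le t+|x_0|/2\}$ avoids the origin. The source is smooth on it, and so are the data at $t=1$. Hence $U$ is smooth up to $t=0$ near $x_0$.

The leading terms of the series are
\begin{equation}\label{eq:leading}
\psi_0=t^{-1}Q(x/t),\qquad\phi_0=0,\qquad A_0=t^{-1}\mathbf a(x/t),\qquad\mu_0=\omega t^{-2}.
\end{equation}
The fields $\Box^0A_0$ and $J^0(\psi_0,A_0)$ are parallel to $(-x_2,x_1,0)$. Their components in this direction are $t^{-3}$ times the two sides of the second equation in \eqref{eq:profile}. So \eqref{eq:profile} says that
\begin{equation}\label{eq:order0}
(H^0(A_0)+\mu_0)\psi_0=0,\qquad\Box^0A_0=J^0(\psi_0,A_0).
\end{equation}
In particular $A_0\in\cA^{-1}$, by \eqref{eq:extension}. From now on the subscript $n$ denotes the order in a series. We consider
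\begin{equation}\label{eq:series}
(\psi,\phi,A,\mu)=\sum_{n\ge0}(\psi_n,\phi_n,A_n,\mu_n),\qquad
\psi_n\in\cS^{n-1},\quad\phi_n,A_n\in\cA^{n-1},\quad\mu_n\in\cT^{n-2},
\end{equation}
with $\phi_n$ and $A_n$ real.

To insert \eqref{eq:series} into \eqref{eq:errors}, we expand $1/r$ in \eqref{eq:cyl} in powers of $x_2$. If $\kappa=0$ we must also expand $\cC$. On axisymmetric functions, the kernel of $(-\Delta)^{-1}$ with respect to $\ud x'$ is
\begin{equation}\label{eq:kernel}
\frac{r'}{4\pi}\int_0^{2\pi}\frac{\ud\varphi}{\sqrt{|x-x'|^2+4rr'\sin^2(\varphi/2)}}=G_1(x,x')\log|x-x'|+G_2(x,x'),
\end{equation}
with $G_1,G_2$ smooth for $r,r'>0$. This is the expansion of the complete elliptic integral at modulus one \cite[(19.12.1)]{DLMF}. In the formal calculation we replace $G_1,G_2$ by their Taylor series at $(0,0)$. A monomial of degree $l$ then sends $\cS^d$ to finite sums $t^{d+l+2}\sum_j(\log t)^jF_j(x/t)$ in which all derivatives of the $F_j$ grow at most polynomially. Thus $\cC|\psi|^2$ is a real series that starts at degree $0$, and the terms of $(\cC|\psi|^2)\psi$ lie in the spaces $\cS^d$, $d\ge-1$.

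With these conventions each error is a series $\sum_{n\ge0}[\cE]_n$, with $[\cE_\psi]_n\in\cS^{n-3}$ and $[\cE_\phi]_n,[\cE_A]_n\in\cA^{n-3}$. The identities \eqref{eq:continuity} hold degree by degree.

\begin{prop}\label{prop:core}
There is a series \eqref{eq:series} with leading terms \eqref{eq:leading} for which $\cE_\psi$, $\cE_\phi$ and $\cE_A$ vanish in every degree.
\end{prop}

We prove this after two lemmas. First we describe how the ground state responds to a change of the vector potential. Let $L_t=H^0(A_0)+\mu_0$. It is a rescaled copy of $t^{-2}L$, so $L_t^{-1}$ maps $\cS^d$ to $\cS^{d+2}$. For a real vector field $U$, the derivative of $H^0$ at $A_0$ in the direction $U$ is the symmetric operator
\[
W^0_U=2U\cdot(i\nabla+A_0)+i\dv^0U-\gamma\sigma\cdot\curl^0U .
\]
Define
\begin{equation}\label{eq:response}
\begin{gathered}
\psi[U]=-L_t^{-1}W^0_U\psi_0,\qquad\mu[U]=-\|f\|^{-2}\la\psi_0,W^0_U\psi_0\ra\in\R,\\
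\cK U=\frac{\mathrm d}{\mathrm d\epsilon}\Big|_{\epsilon=0}J^0(\psi_0+\epsilon\psi[U],A_0+\epsilon U).
\end{gathered}
\end{equation}
Then $\psi[U]\perp\psi_0$, and
\begin{equation}\label{eq:response2}
\big(H^0(A_0+\epsilon U)+\mu_0+\epsilon\mu[U]\big)(\psi_0+\epsilon\psi[U])=O(\epsilon^2).
\end{equation}
Since $\dv^0J^0(\psi,A)=-2\Im(\psi^*H^0(A)\psi)$, this implies $\dv^0\cK U=0$.

We extend $\cK$ complex linearly. By scaling,
\[
\cK\big(t^\lambda u(x/t)\big)=t^{\lambda-2}(Ku)(x/t)
\]
for a fixed operator $K$. The operators $u\mapsto W^0_uQ$ and $J^0$ each lose one derivative, and $L^{-1}$ gains two. Since $Q$ is a Schwartz function, Lemma \ref{lem:L} shows that
\begin{equation}\label{eq:Kbound}
K:\la y\ra^NH^k\to\la y\ra^{-N}H^k\quad\text{is bounded for all }k\ge1,\ N\ge0 .
\end{equation}
In particular $\cK$ maps $\cA^d$ to $\cS^{d-2}$.

We use the analytic Fredholm theorem in the following form \cite[Appendix C]{DZ-19}. If a holomorphic family of Fredholm operators between two Banach spaces is defined on a connected open subset of $\C$ and is invertible at one point, then its inverse is meromorphic on that set.

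\begin{lem}\label{lem:wave}
Let $F\in\cA^{d-2}$ be real.
\begin{enumerate}
\item There is a real $U\in\cA^d$ with $\Box^0U=F$.
\item If $F$ is a vector field with $\dv^0F=0$, there is a real $U\in\cA^d$ with $\dv^0U=0$ and $\Box^0U-\cK U=F$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (2). The proof of (1) is the same, with $K=0$ and no divergence condition.

For $k\ge2$ let $Z^k$ be the space of $u\in H^k_{\rm loc}(\R^2)$ for which the norm $\|\nabla^ku\|+\|u\|_{L^2(|y|<1)}$ is finite. By Poincar\'e's inequality on dyadic balls, $Z^k\subset\la y\ra^NH^k$ for some $N$. Let $\cX^k$ be the space of complex divergence free pairs $(u,v)\in Z^k\times Z^{k-1}$.

Given $(u,v)\in\cX^k$, let $U$ be the free wave with data $(u,v)$ at $t=1$. The formula
\[
e^{\tau\mathbf G}(u,v)=\big(U(t,t\,\cdot),\,t(\p_tU)(t,t\,\cdot)\big),\qquad t=e^\tau,
\]
defines a strongly continuous group on $\cX^k$, by the global and local energy estimates. Its generator acts by
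\[
\mathbf G(u,v)=(y\cdot\nabla u+v,\ \Delta u+v+y\cdot\nabla v).
\]
The polynomial pairs in $\cX^k$ form an invariant subspace $\cP$ of finite dimension. On $\cX^k/\cP$, the expression $(\|\nabla^ku\|^2+\|\nabla^{k-1}v\|^2)^{1/2}$ is an equivalent norm. By energy conservation the group multiplies it by exactly $e^{(k-1)\tau}$. So the generator of the quotient group has its spectrum on the line $\Re\lambda=k-1$.

For $\Re\lambda<k-1$ it follows that the kernel of $\lambda-\mathbf G$ lies in $\cP$, and that its range together with $\cP$ spans $\cX^k$. Hence $\lambda-\mathbf G:D(\mathbf G)\to\cX^k$ is Fredholm. The operator $\mathbf K(u,v)=(0,Ku)$ is compact on $\cX^k$, by \eqref{eq:Kbound} and Rellich's theorem. For $\Re\lambda$ very negative,
\[
(\lambda-\mathbf G)^{-1}=-\int_{-\infty}^0e^{-\lambda\tau}e^{\tau\mathbf G}\ud\tau
\]
has small norm on $\cX^k$, so $\lambda-\mathbf G-\mathbf K$ is inverted by a Neumann series. Therefore $\mathbf R(\lambda)=(\lambda-\mathbf G-\mathbf K)^{-1}$ is meromorphic in $\Re\lambda<k-1$. On $\cX^k\cap\cX^{k'}$ the two Neumann series agree, and hence so do their meromorphic continuations.

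Write $F=t^{d-2}\sum_j(\log t)^jF_j(x/t)$. By \eqref{eq:Aform}, $(0,F_j)\in\cX^k$ for all large $k$. Let $u_j(\lambda)$ be the first component of $\mathbf R(\lambda)(0,F_j)$. The resolvent equation says that
\[
(\Box^0-\cK)\big(t^\lambda u_j(\lambda)(x/t)\big)=t^{\lambda-2}F_j(x/t).
\]
Hence
\[
U=\sum_j\operatorname*{Res}_{\lambda=d}\frac{j!\,t^\lambda u_j(\lambda)(x/t)}{(\lambda-d)^{j+1}}
\]
is divergence free and solves $\Box^0U-\cK U=F$. It is a finite sum $t^d\sum_l(\log t)^lU_l(x/t)$ with $U_l\in Z^k$ for all large $k$. So $U$ is smooth for $t>0$, and $\cK U\in\cS^{d-2}$ by \eqref{eq:Kbound}. By \eqref{eq:extension}, $U\in\cA^d$. Its real part is the required solution.
\end{proof}

\begin{lem}\label{lem:Maxwell}
Let $d\ge0$. Let a real function $q$ and a real vector field $F$ in $\cA^{d-2}$ satisfy $\p_tq+\dv^0F=0$. Then there are real $\phi,U\in\cA^d$ such that $E=-\p_tU-\nabla\phi$ satisfies
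\[
\dv^0E=q,\qquad\curl^0\curl^0U-\p_tE=F .
\]
\end{lem}

\begin{proof}
Solve $\Box^0\phi=q$ and $\Box^0U=F$ by Lemma \ref{lem:wave}. It suffices to arrange that $G=\p_t\phi+\dv^0U\in\cA^{d-1}$ vanishes.

Since $G$ is a smooth free wave for $t>0$, it extends smoothly to $\R^{1+2}$. It is annihilated by a power of $\Lambda-(d-1)$, so its Taylor series at the origin contains only terms of degree $d-1$. After subtracting these terms we are left with an element of $\cA^{d-1}$ of size $O(\zeta^d)$, which must be zero. Thus $G$ is a homogeneous polynomial of degree $d-1$, and $G=0$ if $d=0$.

Choose a homogeneous polynomial $p(x)$ of degree $d$ with $\Delta p=\p_tG(0,\cdot)$. Then $p+\int_0^tG\ud s\in\cA^d$ is a free wave with time derivative $G$. We subtract it from $\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Consider also the mass series
\[
\cM=\int_{\R^2}|\psi|^2(R+x_2)\ud x=R\|f\|^2+\sum_{l\ge1}\cM_l,\qquad\cM_l\in\cT^l .
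\]
Let $n\ge1$, and suppose that the terms of index less than $n$ have been chosen so that, for their sum,
\begin{equation}\label{eq:induction}
[\cE_\psi]_l=[\cE_\phi]_l=[\cE_A]_l=0\quad(0\le l<n),\qquad\cM_l=0\quad(1\le l<n).
\end{equation}
For $n=1$ this follows from \eqref{eq:order0} and $\dv^0A_0=0$.

Adding terms of index $n$ preserves \eqref{eq:induction}. By counting degrees, the quantities of index $n$ change by the following amounts, where $E_n=-\p_tA_n-\nabla\phi_n$:
\begin{equation}\label{eq:changes}
\begin{aligned}
[\cE_\psi]_n&:\quad L_t\psi_n+W^0_{A_n}\psi_0+\mu_n\psi_0,\\
[\cE_\phi]_n&:\quad\dv^0E_n,\\
[\cE_A]_n&:\quad\curl^0\curl^0A_n-\p_tE_n-\tfrac{\mathrm d}{\mathrm d\epsilon}\big|_{\epsilon=0}J^0(\psi_0+\epsilon\psi_n,A_0+\epsilon A_n),\\
\cM_n&:\quad2R\Re\la\psi_0,\psi_n\ra .
\end{aligned}
\end{equation}
We add such terms in two stages.

By \eqref{eq:continuity}, $\dot\cM=-2\Im\int\psi^*\cE_\psi\,(R+x_2)\ud x$. The left side has no term of degree $n-2$. Hence $\la\psi_0,[\cE_\psi]_n\ra$ is real. We first add
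\[
\mu_n'=-\frac{\la\psi_0,[\cE_\psi]_n\ra}{\|f\|^2}\in\cT^{n-2},\qquad
\psi_n'=-L_t^{-1}[\cE_\psi]_n-\frac{\cM_n}{2R\|f\|^2}\psi_0\in\cS^{n-1}.
\]
For the new sum, $[\cE_\psi]_n=0$ and $\cM_n=0$.

For this sum, the part of degree $n-4$ in \eqref{eq:continuity} reads $\p_t[\cE_\phi]_n+\dv^0[\cE_A]_n=0$. Apply Lemma \ref{lem:Maxwell} with $(q,F)=-([\cE_\phi]_n,[\cE_A]_n)$, and call the result $(\phi_n,U')$. By Lemma \ref{lem:wave} there is a divergence free $U''\in\cA^{n-1}$ with
\[
\Box^0U''-\cK U''=\cK U' .
\]
Put $A_n=U'+U''$, and add $(\psi[A_n],\phi_n,A_n,\mu[A_n])$. By \eqref{eq:response2} and $\psi[A_n]\perp\psi_0$, both $[\cE_\psi]_n$ and $\cM_n$ remain zero. By \eqref{eq:changes}, we now have $[\cE_\phi]_n=0$ and $[\cE_A]_n=\Box^0U''-\cK A_n=0$. This is \eqref{eq:induction} for $n+1$.
\end{proof}

\section{Construction of the approximate solution}

\subsection{Summation and correction in the remote region}
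Choose $\epsilon_n\downarrow0$ with $\epsilon_0\le\min\{1,R\}/4$, decreasing so fast that for $n\ge1$ and $|\alpha|,l\le n$,
\[
\big|\p^\alpha_{t,x}\big(\chi(\zeta/\epsilon_n)(\psi_n,\phi_n,A_n)\big)\big|\le2^{-n}\zeta^{n-\frac32-|\alpha|},\qquad
\big|\p_t^l\big(\chi(t/\epsilon_n)\mu_n\big)\big|\le2^{-n}t^{n-\frac52-l}.
\]
This is possible because the extra half power absorbs the constants and the logarithms. Define
\[
(\psi^\sharp,\phi^\sharp,A^\sharp)=\sum_{n\ge0}\chi(\zeta/\epsilon_n)(\psi_n,\phi_n,A_n),\qquad\mu=\sum_{n\ge0}\chi(t/\epsilon_n)\mu_n .
\]
The first sum is locally finite on $\mathbb H$. It defines equivariant fields on $\R^3$ supported in $|x|\le R/2$. For $0<t\le1$, $|x|\le R/2$, $N\ge1$ and all $\alpha,l$,
\begin{equation}\label{eq:Borel}
\begin{aligned}
\Big|\p^\alpha\Big((\phi^\sharp,A^\sharp)-\sum_{n<N}(\phi_n,A_n)\Big)\Big|&\lesssim\zeta^{N-\frac32-|\alpha|},\qquad
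\Big|\p_t^l\Big(\mu-\sum_{n<N}\mu_n\Big)\Big|\lesssim t^{N-\frac52-l},\\
\Big|\p^\alpha\Big(\psi^\sharp-\sum_{n<N}\psi_n\Big)\Big|&\lesssim\zeta^{N-\frac32-|\alpha|}(t/\zeta)^l .
\end{aligned}
\end{equation}
The factor $(t/\zeta)^l$ comes from Taylor's formula in $t$ in the region $t\le|x|$, since the function vanishes to infinite order on $\{t=0,\ x\ne0\}$.

Let $\cE^\sharp$ denote the errors \eqref{eq:errors} of $(\psi^\sharp,\phi^\sharp,A^\sharp,\mu)$. By \eqref{eq:Borel}, each local term in $\cE^\sharp$ has the asymptotic expansion computed in Section \ref{sec:core}, and this expansion can be differentiated. Negative powers of $t$ occur only next to a factor $\psi^\sharp$, which absorbs any power of $\zeta/t$.

The same holds for $(\cC|\psi^\sharp|^2)\psi^\sharp$. Indeed, a remainder of high order in $|\psi^\sharp|^2$ is handled by \eqref{eq:Newton}, and removing the cutoff from a fixed $\psi_n$ changes it by $O(t^\infty)$ in every Schwartz seminorm. A Taylor remainder of order $N$ in \eqref{eq:kernel} contributes $O(\zeta^{N-1}t^{-|\alpha|})$ to $\p^\alpha\cC|\psi^\sharp|^2$, up to powers of $\zeta/t$. To see this, take $x-x'$ as the integration variable, so that no derivative falls on the logarithm.

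Proposition \ref{prop:core} therefore gives, for all $N$ and $\alpha$,
\begin{equation}\label{eq:sharp-errors}
|\p^\alpha\cE^\sharp_\psi|\lesssim t^N,\qquad|\p^\alpha\cE^\sharp_\phi|+|\p^\alpha\cE^\sharp_A|\lesssim\zeta^N .
\end{equation}
In particular $\cE^\sharp_\phi$ and $\cE^\sharp_A$ extend to smooth compactly supported functions on $[0,1]\times\R^3$. They are \emph{flat} on $\{0\}\times\Gamma$, meaning that all their derivatives vanish there. They need not be small in the remote region $|x|\sim R$, and we correct this next.

\begin{lem}\label{lem:remote}
There is an equivariant $A^{\rm re}\in C^\infty([0,1];H^\infty)$, flat on $\{0\}\times\Gamma$, whose fields $E^{\rm re}=-\p_tA^{\rm re}$ and $B^{\rm re}=\curl A^{\rm re}$ satisfy
\[
\curl B^{\rm re}-\p_tE^{\rm re}=-\cE^\sharp_A,\qquad\dv E^{\rm re}(0)=-\cE^\sharp_\phi(0).
\]
\end{lem}

\begin{proof}
Let $q=\cE^\sharp_\phi(0)$. Define $E'=\nabla(-\Delta)^{-1}q\in H^\infty$, and for $|x|<R/2$ define $E''=-(\int_0^{x_1}q(s,x_2)\ud s,0,0)$. Both fields have divergence $-q$, and $E''$ is flat on $\Gamma$. By \eqref{eq:cyl}, $r(E'-E'')$ is a divergence free planar field on the disc $|x|<R/2$. So $E'-E''=\curl(0,0,Z)$ there for a smooth function $Z(x)$. The equivariant field
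\[
E_*=E'-\curl\big(0,0,\chi(8|x|/R)Z\big)
\]
lies in $H^\infty$, has divergence $-q$, and equals $E''$ near $\Gamma$.

Solve the symmetric hyperbolic system
\[
\p_tE^{\rm re}=\curl B^{\rm re}+\cE^\sharp_A,\qquad\p_tB^{\rm re}=-\curl E^{\rm re}
\]
with data $(E_*,0)$ at $t=0$, and put $A^{\rm re}=-\int_0^tE^{\rm re}\ud s$. The data and the source are flat on $\{0\}\times\Gamma$. By induction on the number of time derivatives, so is the solution.
\end{proof}

The approximate solution is $(\psi^\ap,\phi^\ap,A^\ap,\mu)=(\psi^\sharp,\phi^\sharp,A^\sharp+A^{\rm re},\mu)$. We denote its errors by $\cE^\ap$, and we put
\[
V^\ap=\phi^\ap+\cC|\psi^\ap|^2,\qquad\cL=H(A^\ap)+V^\ap+\mu,\qquad\|v\|_{(t)}=\|\nabla v\|+t^{-1}\|v\| .
\]
From now on, norms and inner products of equivariant fields are taken on $\R^3$.

\subsection{Estimates on the error and coercivity}

\begin{lem}\label{lem:ap}
The errors $\cE^\ap$ and all their time derivatives are $O(t^\infty)$ in $L^1$ and in every $H^s$. Moreover $\|\psi^\ap(t)\|^2\to m$ as $t\to0$, and for $0<t\le1$,
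\begin{equation}\label{eq:ap-bounds}
\|\p_{t,X}^\alpha(\psi^\ap,A^\ap,V^\ap)\|_{L^\infty}\lesssim t^{-1-|\alpha|},\qquad
\|\p_{t,X}^\alpha\psi^\ap\|\lesssim t^{-|\alpha|},\qquad|\p_t^l\mu|\lesssim t^{-2-l}.
\end{equation}
There are $c,C>0$ and $T_0\in(0,1]$ such that, for $0<t\le T_0$, we have $\|\psi^\ap\|^2\ge m/2$ and
\begin{equation}\label{eq:coercive}
\la v,\cL v\ra\ge c\|v\|_{(t)}^2-Ct^{-2}|\la\psi^\ap,v\ra|^2
\end{equation}
for every equivariant $v\in H^1(\R^3,\C^2)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:remote},
\[
\cE^\ap_\psi=\cE^\sharp_\psi+\big(H(A^\ap)-H(A^\sharp)\big)\psi^\sharp,\qquad\cE^\ap_A=2|\psi^\sharp|^2A^{\rm re}.
\]
All derivatives of $A^{\rm re}$ are $O(\zeta^N)$, and all derivatives of $\psi^\sharp$ carry the factor $(t/\zeta)^N$, for every $N$. With \eqref{eq:sharp-errors}, both errors are $O(t^\infty)$ with all derivatives. They are supported in $|x|\le R/2$. The function $\cE^\ap_\phi=\cE^\sharp_\phi+\dv E^{\rm re}$ vanishes at $t=0$, so integrating \eqref{eq:continuity} in time gives the same conclusions for it.

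The bounds \eqref{eq:ap-bounds} and the limit $\|\psi^\ap\|^2\to2\pi R\|f\|^2=m$ follow from \eqref{eq:leading}, from \eqref{eq:Borel} with $N=1$, and from \eqref{eq:Newton}.

For \eqref{eq:coercive}, let $\chi_1=\chi(|x|/\sqrt t)$, $\chi_2=(1-\chi_1^2)^{1/2}$ and $v_i=\chi_iv$. The IMS localization formula gives
\[
\la v,\cL v\ra\ge\la v_1,\cL v_1\ra+\la v_2,\cL v_2\ra-Ct^{-1}\|v\|^2 .
\]
On the support of $\chi_2$ we have $|\curl A^\ap|+|V^\ap|\lesssim t^{-1}$. Since $t^2\mu\to\omega$, we get $\la v_2,\cL v_2\ra\ge\frac\omega2t^{-2}\|v_2\|^2$ for small $t$.

On the support of $\chi_1$ put $x=ty$ and $Y(y)=v_1(ty)$. There the quantities
\[
tA^\ap-\mathbf a,\qquad t^2\curl A^\ap-(0,0,b),\qquad t^2(V^\ap+\mu)-\omega,\qquad r-R,\qquad t/r
\]
tend to zero uniformly as $t\to0$. By \eqref{eq:cyl},
\[
\la v_1,\cL v_1\ra=2\pi R\la Y,LY\ra+o(1)\|Y\|_{H^1(\R^2)}^2,\qquad
\la\psi^\ap,v\ra=2\pi Rt\la Q,Y\ra+o(1)\|v\|,
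\]
and $\|v_1\|\simeq t\|Y\|_{L^2(\R^2)}$. Hence \eqref{eq:Lcoercive} gives, for small $t$,
\[
\la v,\cL v\ra\ge ct^{-2}\|v\|^2-Ct^{-2}|\la\psi^\ap,v\ra|^2 .
\]
By \eqref{eq:ap-bounds} we also have $\la v,\cL v\ra\ge\frac12\|\nabla v\|^2-Ct^{-2}\|v\|^2$. A convex combination of these two bounds is \eqref{eq:coercive}.
\end{proof}

\section{Construction of smooth solutions}

We look for $\psi=\psi^\ap+u$ and $A=A^\ap+w$, with $(u,w)$ equivariant and $\dv w=0$. Then $H(A)=H(A^\ap)+W_w+|w|^2$, where
\[
W_w=2w\cdot(i\nabla+A^\ap)-\gamma\sigma\cdot\curl w
\]
is symmetric. Let $\PP_n$ be the composition of $\PP$ with the Fourier projection onto the ball of radius $n$. We study the system
\begin{equation}\label{eq:uw}
\begin{cases}
i\dot u=\cL u+(W_w+|w|^2+V)\psi+\cE^\ap_\psi,\\
\Box w=\PP_n\big(J(\psi,A)-J(\psi^\ap,A^\ap)-\cE^\ap_A\big),\\
V=(-\Delta)^{-1}\big(\kappa|\psi|^2-\kappa|\psi^\ap|^2-\cE^\ap_\phi\big),
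\end{cases}
\end{equation}
with $(u,w,\dot w)=0$ at the time $t_n=1/n$. The first equation is equivalent to
\begin{equation}\label{eq:psi-full}
i\dot\psi=\widetilde H\psi,\qquad\widetilde H=H(A)+V^\ap+\mu+V .
\end{equation}

\subsection{Linear estimates}
For $t\le T_0$ we decompose
\[
u=i\beta\psi^\ap+v,\qquad\beta(t)\in\R,\qquad p(t):=\la\psi^\ap,v\ra\in\R .
\]
These conditions determine $\beta$. We set
\[
\cN=\|v\|_{(t)}+\|w\|_{(t)}+\|\dot w\|+|\beta| .
\]
Note that the phase $\beta$ is measured without a factor $t^{-1}$.

\begin{lem}\label{lem:linear}
Let $(u,w)$ be smooth and equivariant on a subinterval of $(0,T_0]$, with $\dv w=0$ and
\[
i\dot u=\cL u+W_w\psi^\ap+F,\qquad\Box w=G .
\]
For a sufficiently large fixed constant $C_0$, the energy
\[
\cQ=\la v,\cL v\ra+2\Re\la v,W_w\psi^\ap\ra+\|\dot w\|^2+\|\nabla w\|^2+C_0t^{-2}(\|w\|^2+p^2)+\beta^2
\]
satisfies $\cQ\simeq\cN^2$ and
\begin{equation}\label{eq:linear}
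|\dot\cQ|\lesssim t^{-1}\cN^2+\cN\big(\|F\|_{(t)}+\|G\|\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:ap-bounds},
\begin{gather}
|\la v_1,\cL v_2\ra|+t|\la v_1,\dot\cL v_2\ra|\lesssim\|v_1\|_{(t)}\|v_2\|_{(t)},\label{eq:b1}\\
\|W_w\psi^\ap\|+t\|\p_t(W_w\psi^\ap)-W_{\dot w}\psi^\ap\|\lesssim t^{-1}\|w\|_{(t)},\label{eq:b2}\\
|\la v,W_w\psi^\ap\ra|\lesssim t^{-1}\|w\|\|v\|_{(t)} .\label{eq:b3}
\end{gather}
In \eqref{eq:b3} we moved the curl off $w$ by integrating by parts. The equivalence $\cQ\simeq\cN^2$ follows from \eqref{eq:coercive}, \eqref{eq:b1} and \eqref{eq:b3}.

Since $i\dot\psi^\ap=\cL\psi^\ap-\cE^\ap_\psi$, we have $\|\cL\psi^\ap\|\lesssim t^{-1}$, and
\begin{equation}\label{eq:v}
i\dot v=z+\dot\beta\psi^\ap+F',\qquad z=\cL v+W_w\psi^\ap,\qquad F'=F+i\beta\cE^\ap_\psi .
\end{equation}
Consider $\la\psi^\ap,z\ra=\la\cL\psi^\ap,v\ra+\la\psi^\ap,W_w\psi^\ap\ra$. The first term is $O(\cN)$. The second is $O(t^{-1}\cN)$, and it is real. Thus
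\begin{equation}\label{eq:gain}
|\Re\la\psi^\ap,z\ra|\lesssim t^{-1}\cN,\qquad|\Im\la\psi^\ap,z\ra|\lesssim\cN .
\end{equation}
Taking the real and imaginary parts of
\[
i\dot p=i\la\dot\psi^\ap,v\ra+\la\psi^\ap,z+F'\ra+\dot\beta\|\psi^\ap\|^2,
\]
we obtain
\begin{equation}\label{eq:mod}
|\dot\beta|\lesssim t^{-1}\cN+\|F'\|,\qquad|\dot p|\lesssim\cN+\|F'\| .
\end{equation}

The derivative of the first two terms of $\cQ$ is
\[
2\Re\la\dot v,z\ra+\la v,\dot\cL v\ra+2\Re\la v,\p_t(W_w\psi^\ap)\ra .
\]
The last two terms here are $O(t^{-1}\cN^2)$, by \eqref{eq:b1}, \eqref{eq:b2}, and \eqref{eq:b3} applied to $\dot w$. By \eqref{eq:v},
\[
\Re\la\dot v,z\ra=-\dot\beta\Im\la\psi^\ap,z\ra-\Im\la F',z\ra .
\]
This is $O(t^{-1}\cN^2+\cN\|F'\|_{(t)})$, by \eqref{eq:gain}, \eqref{eq:mod}, \eqref{eq:b1} and \eqref{eq:b2}.

Next, $\p_t(\|\dot w\|^2+\|\nabla w\|^2)=2\la\dot w,G\ra$. The remaining terms of $\cQ$ are controlled by \eqref{eq:mod}, together with $\|w\|+|p|\lesssim t\cN$ and $\|F'\|\le t\|F'\|_{(t)}$. Finally $\|F'\|_{(t)}\lesssim\|F\|_{(t)}+\cN$, and \eqref{eq:linear} follows.
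\end{proof}

\subsection{Nonlinear estimates}
For integers $k\ge1$ let
\[
\cN_k=\|u\|_{H^{2k}}+\|w\|_{H^{2k}}+\|\dot w\|_{H^{2k-1}} .
\]
In the next two lemmas, $(u,w)$ is a smooth equivariant solution of \eqref{eq:uw} on $[t_n,t_*]\subset(0,T_0]$ with zero data at $t_n$, and we assume
\begin{equation}\label{eq:bootstrap}
\cN_2(t)\le t^4\qquad\text{on }[t_n,t_*].
\end{equation}
All constants, including those in $O(t^\infty)$, are independent of $n$ and $t_*$. We use Gronwall's inequality in the following form: for a function $Y\ge0$ on $[t_n,t_*]$,
\begin{equation}\label{eq:Gronwall}
\dot Y\le Ct^{-1}Y+O(t^\infty),\quad Y(t_n)=O(t_n^\infty)\quad\Longrightarrow\quad Y=O(t^\infty).
\end{equation}
This follows by integrating the derivative of $t^{-C}Y$.

\begin{lem}\label{lem:low}
Under \eqref{eq:bootstrap},
\begin{equation}\label{eq:low}
\cN_1+\|u\|_{W^{2,\infty}}+\|w\|_{W^{2,\infty}}+\|\dot w\|_{W^{1,\infty}}=O(t^\infty).
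\end{equation}
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:linear} with $F=W_wu+|w|^2\psi+V\psi+\cE^\ap_\psi$. We have
\[
\|(u,w)\|_{H^1}\lesssim t^{-1}\cN,\qquad\|(u,w)\|_{W^{2,\infty}}\lesssim t^4 .
\]
In each product we put the factor $u$ or $w$ that carries the most derivatives in $L^\infty$. This gives
\[
\|W_wu+|w|^2\psi\|_{(t)}\lesssim t^{-1}\|W_wu+|w|^2\psi\|_{H^1}\lesssim t^{-1}\cdot t^{-2}\cdot t^4\cdot t^{-1}\cN=\cN .
\]

The phase $\beta$ does not enter the density or the current at the linear level. Indeed,
\[
|\psi|^2-|\psi^\ap|^2=2\Re\big((\psi^\ap)^*v\big)+|u|^2
\]
is $O(\cN)$ in $L^1\cap L^2$. By \eqref{eq:Newton},
\[
\|V\psi\|_{(t)}\le\|V\|_{L^\infty}\|\psi\|_{(t)}+\|\nabla V\|\|\psi\|_{L^\infty}\lesssim t^{-1}\cN+O(t^\infty).
\]
Similarly, let $J'$ be the derivative of $J(\cdot,A^\ap)$ at $\psi^\ap$. Then
\begin{equation}\label{eq:Jdiff}
J(\psi,A)-J(\psi^\ap,A^\ap)=J'u+J(u,A^\ap)-2|\psi|^2w .
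\end{equation}
Since $J'(i\psi^\ap)=0$, we have $\|J'u\|=\|J'v\|\lesssim t^{-1}\|v\|_{(t)}$. The other two terms in \eqref{eq:Jdiff} are also $O(t^{-1}\cN)$ in $L^2$.

Lemma \ref{lem:linear} now gives $\dot\cQ\le Ct^{-1}\cQ+O(t^\infty)$, and $\cQ(t_n)=0$. By \eqref{eq:Gronwall}, $\|u\|+\|w\|+\|\dot w\|=O(t^\infty)$. Interpolation with \eqref{eq:bootstrap} and the Sobolev embedding give \eqref{eq:low}.
\end{proof}

\subsection{Higher order estimates}

\begin{lem}\label{lem:high}
Under \eqref{eq:bootstrap}, $\cN_k=O(t^\infty)$ for every $k\ge1$.
\end{lem}

\begin{proof}
The case $k=1$ is in Lemma \ref{lem:low}. Let $k\ge2$, and assume $\cN_{k-1}=O(t^\infty)$. We write $\lo$ (lower order) for any quantity bounded by
\[
Ct^{-C}\big(\|u\|_{H^{2k-1}}+\|w\|_{H^{2k-1}}+\|\dot w\|_{H^{2k-2}}\big)+O(t^\infty).
\]
By interpolation with \eqref{eq:low} and Young's inequality, for each fixed $\epsilon>0$,
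\begin{equation}\label{eq:lo}
\lo\le\epsilon\cN_k+O(t^\infty).
\end{equation}
So we only need to track the power of $t$ in the terms of top order. We use the inequality $\|Y_1Y_2\|_{H^s}\lesssim\|Y_1\|_{L^\infty}\|Y_2\|_{H^s}+\|Y_1\|_{H^s}\|Y_2\|_{L^\infty}$, and the fact that $H^s$ multiplies $H^l$ for $s\ge2$ and $0\le l\le s$.

\medskip\noindent
\textit{Step 1. The coefficients.}
The source of $V$ in \eqref{eq:uw} is $O(t^\infty)$ in $L^1\cap H^{2k-2}$. The equation for $u$ then gives $\|\dot u\|_{H^{2k-4}}=O(t^\infty)$, so the source of $\dot V$ is $O(t^\infty)$ in $L^1\cap H^{2k-4}$. By \eqref{eq:Newton}, $V$ and $\dot V$ multiply $H^l$ with norm $O(t^\infty)$ for $0\le l\le2k-2$.

Write $\widetilde H=-\Delta+\cV$, where
\[
\cV=2iA\cdot\nabla+i\dv A^\ap+|A|^2-\gamma\sigma\cdot\curl A+V^\ap+\mu+V .
\]
The functions $w,\dot w,\nabla w,\nabla\dot w$ are bounded in $H^{2k-4}\cap L^\infty$. Hence $\cV$ and $\dot\cV$ map $H^{l+1}$ to $H^l$ with norm $O(t^{-C})$ for $0\le l\le2k-4$. Expanding the power, we find
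\begin{equation}\label{eq:power}
\widetilde H^{k-1}=(-\Delta)^{k-1}+\cR,\qquad\|\cR Y\|+\|\dot\cR Y\|\lesssim t^{-C}\|Y\|_{H^{2k-3}} .
\end{equation}

\medskip\noindent
\textit{Step 2. The energy.}
Let $S=(W_w+|w|^2+V)\psi^\ap+\cE^\ap_\psi$, and put
\[
U=i\dot u=\widetilde Hu+S,\qquad\cY^2=\|\widetilde H^{k-1}U\|^2+\|w\|_{H^{2k}}^2+\|\dot w\|_{H^{2k-1}}^2 .
\]
The expression $\cV u+S$ contains at most one derivative of $(u,w)$ in each term, so $\|\cV u+S\|_{H^{2k-2}}=\lo$ Hence $\|U\|_{H^{2k-3}}=\lo$, and by \eqref{eq:power}, $\|\widetilde H^{k-1}U-(-\Delta)^ku\|=\lo$ With \eqref{eq:lo} this gives
\begin{equation}\label{eq:equiv}
\cN_k\lesssim\cY+O(t^\infty),\qquad\cY\lesssim\cN_k+O(t^\infty).
\end{equation}
In particular $\cY(t_n)=O(t_n^\infty)$.

\medskip\noindent
\textit{Step 3. The evolution.}
Differentiating the definition of $U$ gives
\begin{equation}\label{eq:Uk}
(i\p_t-\widetilde H)\widetilde H^{k-1}U=i\dot\cR U+i\widetilde H^{k-1}(\dot\cV u+\dot S).
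\end{equation}
We split
\[
\dot\cV u+\dot S=-\gamma(\sigma\cdot\curl\dot w)\psi+S_1 .
\]
The remainder $S_1$ involves $u$ and $w$ with at most one space derivative, and $\dot w$, $V$, $\dot V$ with none. By \eqref{eq:low} and Step 1, $\|S_1\|_{H^{2k-2}}=\lo$ The first term is of lower order in $H^{2k-3}$. In $H^{2k-2}$, the Leibniz rule bounds it by
\[
C\big(\|\psi^\ap\|_{L^\infty}+\|u\|_{H^{2k-2}}\big)\|\dot w\|_{H^{2k-1}}+\lo\lesssim t^{-1}\cN_k+\lo
\]
By \eqref{eq:power}, the right side of \eqref{eq:Uk} is therefore bounded in $L^2$ by $Ct^{-1}\cN_k+\lo$

In the same way, \eqref{eq:Jdiff} gives
\[
\|\Box w\|_{H^{2k-1}}\lesssim\big(\|\psi^\ap\|_{L^\infty}+\|u\|_{L^\infty}\big)\|u\|_{H^{2k}}+\lo\lesssim t^{-1}\cN_k+\lo
\]
The operator $\widetilde H$ is symmetric. Combining the $L^2$ identity for \eqref{eq:Uk} with the wave energy identity, \eqref{eq:lo} and \eqref{eq:equiv}, we obtain
\[
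\p_t\cY^2\le C_kt^{-1}\cY^2+O(t^\infty).
\]
By \eqref{eq:Gronwall} and \eqref{eq:equiv}, $\cN_k=O(t^\infty)$.
\end{proof}

\subsection{Construction of the blow up solution}

\begin{prop}\label{prop:exact}
There are $T>0$ and an equivariant pair $(u,w)\in C^\infty((0,T];H^\infty)$ with $\dv w=0$ that solves \eqref{eq:uw} with $\PP$ in place of $\PP_n$, and satisfies $\cN_k=O(t^\infty)$ for every $k$.
\end{prop}

\begin{proof}
For fixed $n$, the system \eqref{eq:uw} is locally solvable by the usual iteration. Given $(\psi,w)$, compute $A$, $V$ and the current, and solve the linear equation \eqref{eq:psi-full} and the linear wave equation. All Sobolev norms of $w$ are equivalent, and $\PP_n$ absorbs the derivative in the current. The only first order term in \eqref{eq:psi-full} is $2iA\cdot\nabla$ with $A$ real, so the $H^s$ energy estimate loses no derivative. Hence the iterates are bounded in $H^4$ and converge in $H^3$, for a time that depends only on $n$ and on a bound for $\cN_2$. The estimate $\p_t\|\psi\|_{H^s}\le C(n,s,\cN_2)\|\psi\|_{H^s}$ propagates smoothness. So there is a smooth equivariant solution $(u^{(n)},w^{(n)})$ with zero data at $t_n$, and it continues as long as $\cN_2$ is bounded.

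By Lemma \ref{lem:high}, the assumption \eqref{eq:bootstrap} implies $\cN_2\le C_*t^5$, with $C_*$ independent of $n$ and $t_*$. Let $T=\min\{T_0,(2C_*)^{-1}\}$. By continuity, for all large $n$ the solution exists on $[t_n,T]$ and satisfies \eqref{eq:bootstrap} there. Thus $\cN_k=O(t^\infty)$ on $[t_n,T]$ for every $k$, uniformly in $n$.

The equations now bound $\dot u^{(n)}$ and $\ddot w^{(n)}$ in every $H^s$, locally uniformly on $(0,T]$. By the Arzel\`a--Ascoli theorem, a subsequence of $(u^{(n)},w^{(n)},\dot w^{(n)})$ converges with all space derivatives, locally uniformly on $(0,T]\times\R^3$. The limit satisfies the same bounds.

The densities are bounded in $L^1\cap L^\infty$, and the Newton kernel vanishes at infinity. So the potentials $V^{(n)}$ converge locally uniformly to the potential of the limit. The currents converge weakly in $L^2$, and $\PP_n\to\PP$ strongly. Hence the limit solves \eqref{eq:uw} with $\PP$ in place of $\PP_n$. It is locally Lipschitz in time with values in every $H^s$, and then smooth in time by the equations.
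\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $f,b$ from Lemma \ref{lem:profile} and $(u,w)$ from Proposition \ref{prop:exact}. Put $\psi=\psi^\ap+u$, $A=A^\ap+w$, and
\[
\phi=\phi^\ap+(-\Delta)^{-1}\big(|\psi|^2-|\psi^\ap|^2-\cE^\ap_\phi\big).
\]
Then $\cE_\phi=0$. Since $\phi+\cC|\psi|^2=V^\ap+V$, equation \eqref{eq:psi-full} gives $\cE_\psi=0$. The equation for $w$ says that $\PP\cE_A=0$, and \eqref{eq:continuity} gives $\dv\cE_A=0$. As $\cE_A\in L^2$, it vanishes.

The transformations \eqref{eq:gauge} and \eqref{eq:reversal} now produce a smooth solution of \eqref{eq:MP} on $[0,T)$. Its mass is constant, so it equals $m$ by Lemma \ref{lem:ap}. These transformations preserve $|\psi|$ and change only the sign of $B$. We may therefore check the remaining assertions before the time reversal, as $t\to0$.

The corrections $u,w$ are $O(t^\infty)$ in every $H^s$. So (2) and (3) follow from \eqref{eq:leading}, \eqref{eq:Borel} and Lemma \ref{lem:remote}. Here we use $f>0$ for the smooth convergence of $|\psi|$. The same formulas give
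\[
t\|B(t)\|\to\sqrt{2\pi R}\,\|b\|_{L^2(\R^2)} .
\]
In any gauge $\|\nabla\psi\|\ge\|\nabla|\psi|\|$, and this is $\gtrsim t^{-1}$ by \eqref{eq:core}. For the upper bound, note that $\|\nabla\Theta\|_{L^6}\lesssim\|A\|_{L^6}\lesssim t^{-2/3}$ and $\|\psi\|_{L^3}\lesssim t^{-1/3}$. Hence $\|\nabla(e^{-i\Theta}\psi)\|\lesssim t^{-1}$. After decreasing $T$ if necessary, this proves \eqref{eq:rate}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC-79} Y.~Aharonov and A.~Casher, \emph{Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}, Phys. Rev. A \textbf{19} (1979), 2461--2462.

\bibitem{BT-09} I.~Bejenaru and D.~Tataru, \emph{Global wellposedness in the energy space for the Maxwell--Schr\"odinger system}, Comm. Math. Phys. \textbf{288} (2009), 145--198.

\bibitem{BEZ-98} F.~Bentosela, P.~Exner and V.~A.~Zagrebnov, \emph{Anomalous electron trapping by magnetic flux tubes and electric current vortices}, arXiv:math-ph/9810016.

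\bibitem{DZ-19} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Grad. Stud. Math. 200, Amer. Math. Soc., 2019.

\bibitem{FLL-86} J.~Fr\"ohlich, E.~H.~Lieb and M.~Loss, \emph{Stability of Coulomb systems with magnetic fields. I. The one-electron atom}, Comm. Math. Phys. \textbf{104} (1986), 251--270.

\bibitem{GMM-25} P.~Germain, N.~J.~Mauser and J.~M\"oller, \emph{Local wellposedness and global weak solutions of the Pauli--Darwin/Poisswell equations}, arXiv:2506.22333.

\bibitem{GM-94} L.~Glangetas and F.~Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. Part I}, Comm. Math. Phys. \textbf{160} (1994), 173--215.

\bibitem{GNS-95} Y.~Guo, K.~Nakamitsu and W.~Strauss, \emph{Global finite-energy solutions of the Maxwell--Schr\"odinger system}, Comm. Math. Phys. \textbf{170} (1995), 181--196.

\bibitem{HR-11} J.~Holmer and S.~Roudenko, \emph{A class of solutions to the 3D cubic nonlinear Schr\"odinger equation that blows up on a circle}, Appl. Math. Res. Express (2011), 23--94.

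\bibitem{K-20} T.~F.~Kieffer, \emph{Time global finite-energy weak solutions to the many-body Maxwell--Pauli equations}, Comm. Math. Phys. \textbf{377} (2020); arXiv:1904.06748.

\bibitem{K-thesis} T.~F.~Kieffer, \emph{The Maxwell--Pauli equations}, Ph.D. thesis, Georgia Institute of Technology, 2020; arXiv:2005.06556.

\bibitem{KST-08} J.~Krieger, W.~Schlag and D.~Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008), 543--615.

\bibitem{LS-10} E.~H.~Lieb and R.~Seiringer, \emph{The stability of matter in quantum mechanics}, Cambridge University Press, 2010.

\bibitem{L-26} J.~Liu, \emph{Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions}, arXiv:2611.38976.

\bibitem{LY-86} M.~Loss and H.-T.~Yau, \emph{Stability of Coulomb systems with magnetic fields. III. Zero energy bound states of the Pauli operator}, Comm. Math. Phys. \textbf{104} (1986), 283--290.

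\bibitem{M-90} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

\bibitem{DLMF} F.~W.~J.~Olver et al. (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, 2010.

\bibitem{OT-92} T.~Ozawa and Y.~Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. \textbf{28} (1992), 329--361.

\bibitem{R-06} P.~Rapha\"el, \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. \textbf{134} (2006), 199--258.

\bibitem{Y-26} Y.~Yin, \emph{Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension $3$}, arXiv:2611.12052.

\bibitem{Z-11} I.~Zwiers, \emph{Standing ring blowup solutions for cubic nonlinear Schr\"odinger equations}, Anal. PDE \textbf{4} (2011), 677--727.

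\end{thebibliography}

\end{document}
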